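\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\vv}{\mathsf{v}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\sw}{sw}

\begin{document}

\title[A formula for the real Seiberg--Witten degree]{A spanning tree formula for the real Seiberg--Witten degree and a Meng--Taubes theorem for $Pin^-(2)$ monopoles}
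\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Miyazawa's degree of a knot is the signed count of real Seiberg--Witten solutions on its double branched cover. We compute this count, for every link of non-zero determinant and every $Spin^c$ structure, as a sum over the spanning trees of a Tait graph. As applications, we show for every knot that it agrees up to sign with the Euler characteristic of the real Heegaard Floer homology of Guth--Manolescu, and that the absolute value of its Fourier transform is the square root of a twisted Alexander invariant. In particular $|\deg(K)|=|\Delta_K(i)|$ for every knot $K$ of determinant one.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
In this paper, we compute the signed count of solutions of the real Seiberg--Witten equations on the double branched cover $Y$ of an arbitrary knot $K\subset S^3$. These equations were studied by G.~Tian--S.~Wang \cite{TW}. On the quotient orbifold they are the $Pin^-(2)$ monopole equations of N.~Nakamura \cite{Na}. Their Dirac operator is only real linear, so that signs are a serious matter. J.~Miyazawa \cite{Mi1} determined the action of gauge transformations on orientations in dimension four by localizing a mod $2$ index. In \cite{Mi2} he defined an integer invariant $|\deg(K)|$, found the value $3$ for the pretzel knot $P(-2,3,7)$, and deduced that $S^4$ contains exotic projective planes. There is a similar integer $\deg(K,\fs)$ for each $Spin^c$ structure $\fs$ on $Y$, and $|\deg(K)|$ corresponds to the spin structure $\fs_0$.

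Our main theorem is a closed formula for all of these integers in terms of a diagram (Theorem \ref{main}). Earlier computations concern special families: see S.~Kang--J.~Park--M.~Taniguchi \cite{KPT} and Y.~Fukumoto--M.~Taniguchi \cite{FT} for plumbed and Seifert fibered covers, and \cite{MPT} for satellites. G.~Guth--C.~Manolescu \cite{GM} defined real Heegaard Floer homology $\widehat{HFR}$, which is conjecturally isomorphic to the real monopole Floer homology of J.~Li \cite{Li1}. Its Euler characteristic is computable, and Srivastava \cite{Sr} identified the total Euler characteristic with $\Delta_K(i)$. The problem of finding the Seiberg--Witten analogue of this calculation is raised in \cite{Li2}.

We give two applications. The first is the conjectured comparison at the level of Euler characteristics (Theorem \ref{HF}): for every $K$ and $\fs$,
\[
|\deg(K,\fs)|=|\chi(\widehat{HFR}(Y,\fs))|.
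\]
The second is a real version of the theorem of G.~Meng--C.~Taubes \cite{MT} (Theorem \ref{torsion}). A character $\psi$ of $H_1(Y)$ determines a $Pin^-(2)$ representation $\varrho_\psi$ of the knot group, and its twisted Alexander invariant satisfies
\[
\Bigl|\sum_{\fs}\deg(K,\fs)\,\psi(\fs-\fs_0)\Bigr|^2=2\,|\Delta_{K,\varrho_\psi}(1)|.
\]
We do not prove an isomorphism of the Floer groups themselves.

Our method is to localize the degree to the exterior of a lifted crossing arc. The degrees of the Dehn fillings are then the values of one functional on lines in a punctured plane of flat connections. The orientation changes around every puncture, and a $\bmod\ 2$ index fixes the remaining signs. As a result the large surgeries determine all the others, and the problem reduces to alternating links. Gluing along a torus in this manner goes back to work such as \cite{Lim}. The Heegaard Floer models for our argument are the surgery formula of \cite{OS2} and the immersed curves of \cite{HRW}. The characteristic vectors in our formula are those of J.~Greene's spanning tree model \cite{Gr}.

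The paper has the following plan. Section 2 fixes conventions and defines the degree with its sign. Section 3 states and proves the main theorem, except for one gluing statement, which is proved in the Appendix. Section 4 contains two examples, and Section 5 the applications.

\section{Definition of the degree}
\subsection{Conventions}
\begin{itemize}
\item An \emph{orientation} of a real Fredholm operator $L$ of index zero is a class of compact operators $K$ with $L+K$ invertible. Here $K\sim K'$ if $(L+K)^{-1}(L+K')$ has Leray--Schauder degree $1$; see \cite{BF}. This is the same as an orientation of the determinant line. An invertible operator has the \emph{natural} orientation $K=0$. Transport along a path of self-adjoint operators with invertible ends multiplies the natural orientation by the parity sign of the spectral flow. Orientations of operators with compact difference are identified along the linear path.
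\item Let $L_t$, $t\in[t_0,t_1]$, be an oriented path of such operators. Consider a map $(t,\phi)\mapsto(f(t,\phi),L_t\phi+c(t,\phi))$, where $f$ is real valued and $f,c$ are compact. If its zeros are bounded and avoid $t=t_0,t_1$, its \emph{degree} is the Leray--Schauder degree obtained after composing with $(L_t+K_t)^{-1}$. The degree of $L+c$ is defined likewise.
\item Clifford multiplication $\rho$ is as in \cite{KM}. We put $q(\phi)=\rho^{-1}(\phi\phi^*)_0$, and $F_A$ is half the curvature of the determinant line. For an imaginary $1$-form and function $b=(a,f)$, we put $\cD b=(*da-df,-d^*a)$ and $b\cdot\phi=\rho(a)\phi+f\phi$.
\end{itemize}
If $s$ is the scalar curvature, the Lichnerowicz formula gives
\begin{equation}\label{weitz}
\|(D_A+f)\phi\|^2=\|\nabla_A\phi\|^2+\|f\phi\|^2+\int\Bigl(\frac s4|\phi|^2+\langle\rho(df-*F_A)\phi,\phi\rangle\Bigr).
\end{equation}

\subsection{The real Seiberg--Witten map}
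Let $Y$ be the double branched cover of a link of non-zero determinant, so that $b_1(Y)=0$. Let $\iota$ be the covering involution, and choose an invariant metric. Each $Spin^c$ structure $\fs$ has a \emph{real structure} $I$, unique up to isomorphism \cite{Li1}. This is an antilinear isometric involution of the spinor bundle which covers $\iota$ and respects Clifford multiplication. Unless we speak of a complex index, spinors and connections will be $I$-invariant, and imaginary forms will satisfy $\iota^*b=-b$. The operator $\cD$ is invertible on such forms.

Let $A_0$ be a flat connection. The real Seiberg--Witten equations in Coulomb gauge are
\[
\cD b+(q(\phi),0)=0,\qquad D_{A_0}\phi+b\cdot\phi=0.
\]
Solving the first equation for $b=b(\phi)$, we obtain a map
\[
\sw\colon L^2_1\to L^2,\qquad \sw(\phi)=D_{A_0}\phi+b(\phi)\cdot\phi .
\]
Its nonlinear term is compact, and its zeros are bounded by \eqref{weitz}.

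Let $W$ be a simply connected $4$-manifold with boundary $Y$, and let $\fc$ be a $Spin^c$ structure on $W$ extending $\fs$. No involution of $W$ is needed. Take a connection $A$ and an invariant real function $\eta$ such that $D_A+\eta$ is invertible. Let $\ind(W,\fc)$ be the complex index of a Dirac operator on $W$ with a cylindrical end modelled on $D_A+\eta$. We define $o_{\fc}$ to be $(-1)^{\ind(W,\fc)}$ times the natural orientation of $D_A+\eta$. The complex Dirac operator on $Y$ is the complexification of the real one, so their spectral flows agree. Hence $o_\fc$ is independent of $A$ and $\eta$, and is continuous in the metric.

\begin{definition}
We write $\deg(Y,\fc)$ for the degree of $\sw$ with respect to $o_\fc$.
\end{definition}

This integer is independent of the metric by homotopy invariance. If $\fc$ and $\fc'$ both extend $\fs$, the index theorem gives
\begin{equation}\label{change}
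\deg(Y,\fc')=(-1)^{(c_1(\fc')^2-c_1(\fc)^2)/8}\deg(Y,\fc).
\end{equation}

\begin{definition}
If $Y$ is branched over a knot $K$, take $W$ to be spin and put
\[
\deg(K,\fs)=(-1)^{c_1(\fc)^2/8}\deg(Y,\fc).
\]
\end{definition}
The exponent is a rational number with odd denominator, so its parity is defined. Gluing two choices of $(W,\fc)$ and applying Rokhlin's theorem shows that $\deg(K,\fs)$ depends only on $K$ and $\fs$.

\begin{lemma}\label{Lspace}
The number $|\deg(Y,\fc)|$ is the absolute value of the Euler characteristic of the real Floer homotopy type of $(Y,\fs)$. In particular $|\deg(K,\fs_0)|$ is the invariant $|\deg(K)|$ of \cite{Mi2}. If $Y$ is an $L$-space and $d(Y,\fs)=(c_1(\fc)^2-\sigma(W))/4$, then $\deg(Y,\fc)=1$.
\end{lemma}
\begin{proof}
Let $X$ be the Conley index of a finite dimensional approximation of the ordinary Seiberg--Witten flow \cite{Ma}. It is a finite $O(2)$-complex, where $O(2)$ is generated by $S^1$ and $I$. The real Floer homotopy type is a desuspension of $X^I$. Let $E=E_f\oplus E_s$ be the non-positive eigenspace of the linearization, split into forms and spinors, so that $X^{S^1}\simeq S^{E_f}$. Take $\eta$ to be a small negative constant. The Poincar\'e--Hopf theorem for the Conley index \cite{Mc} gives
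\begin{equation}\label{hopf}
\tilde\chi(X^I)=(-1)^{\dim E^I+\ind(W,\fc)}\deg(Y,\fc),
\end{equation}
since eliminating $b$ does not alter the degree. This proves the first assertion.

By \cite{LM}, the homology of $X$, shifted down by $\dim E+2\ind(W,\fc)-(c_1(\fc)^2-\sigma(W))/4$, is $\widehat{HF}(Y,\fs)$. Under the last hypothesis, $X$ is therefore a rational homology sphere of dimension $\dim E_f+2m$, where $m=\dim_\C E_s+\ind(W,\fc)$. By localization, a generator of the free $\Q[U]$-module $\tilde H^*_{S^1}(X;\Q)$ restricts to a non-zero multiple of $U^m$ times the Thom class of $E_f$. The involution $I$ acts on $U$ by $-1$ and on the Thom class by $(-1)^{\dim E_f-\dim E_f^I}$. The Lefschetz theorem now gives $\tilde\chi(X^I)=(-1)^{\dim E_f^I+m}$. Compare this with \eqref{hopf}.
\end{proof}

\section{Proof of the Main Theorem}
\subsection{Statement of the Main Theorem}
Let $G$ be a connected plane graph without loops, with a root vertex and an integer weight $n_e$ on each edge. Put a disk in each face of $G$ in $S^2$, and join the disks by a band with $n_e$ half twists across each edge $e$. The resulting surface $F$ bounds a link, and every link arises in this way with all $n_e=\pm1$.

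Let $\Lambda=H_1(F)$ be the lattice of integer functions on the vertices modulo constants. An oriented edge defines $\partial e\in\Lambda^*$ by $\partial e\cdot v=v(\text{head})-v(\text{tail})$. The Goeritz form is
\[
Q(v)=\sum_e n_e(\partial e\cdot v)^2,
\]
and we also write $Q\colon\Lambda\to\Lambda^*$. The double cover $W$ of $B^4$ branched along the pushed-in surface $F$ is simply connected and has intersection lattice $(\Lambda,-Q)$ \cite{GL}. This fixes our sign convention for half twists. We call $w\in\frac12\Lambda^*$ \emph{admissible} if $2w\cdot v\equiv Q(v)\bmod 2$ for all $v$. When $\det Q\ne0$, we put $\deg(G,w)=\deg(\partial W,\fc)$, where $c_1(\fc)=2w$.

\begin{definition}
A spanning tree $T$ orients the edges as follows. An edge of $T$ points away from the root. Any other edge $e$ points clockwise along the unique cycle in $T\cup e$. With these orientations, a \emph{state} is a pair of a spanning tree $T$ and a $1$-chain $z=\sum z_ee$ such that
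\[
z_e=\frac{n_e}2\quad(e\notin T),\qquad z_e\in\frac{n_e}2+\Z,\ \ -\frac{|n_e|}2<z_e\le\frac{|n_e|}2\quad(e\in T).
\]
Its sign is $\epsilon(T)=\prod_{e\in T}\sgn n_e$. Let $P(w)$ be the signed number of states with $\partial z=w$.
\end{definition}
If all $n_e=\pm1$, each spanning tree carries exactly one state.

\begin{theorem}[The main theorem]\label{main}
If $\det Q\ne0$, then for every admissible $w$,
\begin{equation}\label{formula}
\deg(G,w)=\sgn(\det Q)\sum_{v\in\Lambda}(-1)^{w\cdot v+Q(v)/2}\,P(w+Qv).
\end{equation}
\end{theorem}

We first describe how the sum depends on one weight. We then show that the degree depends on it in the same way. Finally we treat positive weights and conclude by induction.

\subsection{Staircase sums}\label{stair}
In this subsection and the next, we fix an oriented edge $e$ and vary its weight $n=n_e$, writing $G_n,Q_n,W_n$ and $Y_n=\partial W_n$. We assume that the restriction $Q_\infty$ of $Q$ to $\{\partial e\cdot v=0\}$ is nondegenerate. It is the form of the contracted graph $G/e$, and
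\begin{equation}\label{det}
\det Q_n=(n-n_*)\det Q_\infty
\end{equation}
for some $n_*\in\Q$. A \emph{strip} means a set $\{(x,y):|y-n_*x|\le C\}$. For $b<a$ we interpret $\sum_{a\le y<b}$ as $-\sum_{b\le y<a}$.

\begin{definition}
For integers $n\ne n_*$ and $j$, put $y_x=j+nx$ and $\epsilon_x=(-1)^{jx+nx(x-1)/2}$, so that $\epsilon_{x+1}=(-1)^{y_x}\epsilon_x$. A function $S(n,j)$ is a \emph{staircase sum} if there are functions $\hh,\vv\colon\Z^2\to\Z$, supported in a strip, with
\begin{equation}\label{stairsum}
S(n,j)=\sum_{x\in\Z}\epsilon_x\Bigl(\hh(x,y_x)+\sum_{y_{x-1}\le y<y_x}\vv(x,y)\Bigr).
\end{equation}
\end{definition}

\begin{lemma}\label{unique}
A staircase sum which vanishes for all sufficiently large $n$ and all $j$ vanishes identically.
\end{lemma}
\begin{proof}
Given $(x,y)$, take $n$ very large and $j=y-nx$. Only the columns $x$ and $x+1$ contribute to \eqref{stairsum}, and we get
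\[
\hh(x,y)+\sum_{y'<y}\vv(x,y')+(-1)^y\sum_{y'\ge y}\vv(x+1,y')=0.
\]
For large $y$ this says that $\sum_{y'}\vv(x,y')=0$. Thus $u(x,y)=\sum_{y'<y}\vv(x,y')$ is supported in a strip, and $\hh(x,y)=(-1)^yu(x+1,y)-u(x,y)$. For arbitrary $(n,j)$, the $x$-th term of \eqref{stairsum} is then $\epsilon_{x+1}u(x+1,y_x)-\epsilon_xu(x,y_{x-1})$. The sum telescopes to zero.
\end{proof}

\begin{lemma}\label{comb}
Let $w_0$ be admissible for $Q_0$, and put $w_{n,j}=w_0+(j-\frac n2)\partial e$. The sum over $\Lambda$ in \eqref{formula} for $(G_n,w_{n,j})$ is a staircase sum.
\end{lemma}
\begin{proof}
Fix $T$ and the part of a state away from $e$. If $e\notin T$, the coefficient of our oriented edge $e$ is $n/2$ or $-n/2$. If $e\in T$, it runs with sign over $(-n/2,n/2]$ or $[-n/2,n/2)$. These two ranges differ only by their end points. Hence there are finitely supported functions $P^-,P^+,P^0$, independent of $n$, such that for $u\in w_0+\Lambda^*$ and $y\in\Z$,
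\[
P\bigl(u+(y-\tfrac n2)\partial e\bigr)=P^-(u+y\partial e)+P^+(u+(y-n)\partial e)+\sum_{y-n\le y'<y}P^0(u+y'\partial e).
\]
If $x=\partial e\cdot v$, then $w_{n,j}+Q_nv=w_0+Q_0v+(y_x-\frac n2)\partial e$. The sign attached to $v$ in \eqref{formula} is $\epsilon_x(-1)^{w_0\cdot v+Q_0(v)/2}$. For $\bullet\in\{-,+,0\}$, put
\[
p^\bullet(x,y)=\sum_{\partial e\cdot v=x}(-1)^{w_0\cdot v+Q_0(v)/2}P^\bullet(w_0+Q_0v+y\partial e).
\]
The kernel of $(v,y)\mapsto Q_0v+y\partial e$ projects isomorphically to the line $y=n_*x$. So these sums are finite and are supported in a strip. Take $\vv=p^0$ and $\hh(x,y)=p^-(x,y)+(-1)^yp^+(x+1,y)$.
\end{proof}

\subsection{Localization to the knot exterior}
Deleting the band of $e$ from $F$ gives a $4$-manifold $W_\infty$ whose boundary $Y_\infty$ is a rational homology sphere. Let $N$ be the double branched cover of the complement of a ball containing the band. The involution acts on the torus $\partial N$ as $-1$. We have Dehn fillings $Y_\infty=N\cup V_\infty$ and $Y_n=N\cup V_n$ along slopes $\mu_\infty$ and $\mu_n=\mu_0-n\mu_\infty$, for a suitable orientation of $\mu_\infty$. The manifold $W_n$ is obtained from $W_\infty$ by attaching a $2$-handle along the core of $V_\infty$. Its cocore is dual to $\partial e$.

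\begin{proposition}\label{surgery}
For each $Spin^c$ structure $\fc_\infty$ on $W_\infty$, there is an extension $w_0$ to $W_0$ such that $\sgn(n-n_*)\deg(G_n,w_{n,j})$ is a staircase sum.
\end{proposition}

\subsubsection{Step 1}
We express the degree by a problem on $N$. Choose an invariant metric on $N$ which is a flat product near the boundary. Give each $V_n$, including $V_\infty$, a $T^2$-invariant metric of non-negative curvature with the same product boundary. For this, take a quotient of $(\text{a rotationally symmetric cap})\times\R$ by a screw motion. Let $Y_{n,R}$ be $Y_n$ with a neck $[-R,R]\times T^2$ inserted. A hat will denote the attachment of a cylindrical end.

Restrict $\fc_\infty$ and its real structure to $N$. A real $Spin^c$ structure on $V_\infty$ is unique up to isomorphism, so we may assume that it is translation invariant near $\partial N$. The translation invariant flat connections on $\partial N$ form an affine plane $\cP$. They are all real, since $\iota$ acts on constant $1$-forms by $-1$. Let $x,y$ be the holonomy coordinates along $\mu_\infty,\mu_0$, normalized to be integers when the connection extends flatly over $V_\infty,V_0$ respectively. Their common sign will be fixed in Step 2. The Dirac operator of the torus is invertible exactly on
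\[
\cP^*=\cP\setminus(\Z+\tfrac12)^2 .
\]
The connections which extend flatly over $V_n$ form the lines
\[
\ell_{n,j}=\{y=nx+j-\tfrac n2\}\subset\cP^*,\qquad j\in\Z .
\]
Each line determines an extension of the spinor bundle over $V_n$. The real structure extends too. Indeed, the line contains a spin connection, for which $I$ is, up to a constant phase, the composite of a lift of $\iota$ with the quaternionic structure. We arrange that the given extension over $V_\infty$ corresponds to the line $x=0$.

Choose connections $A_p$ on $\hat N$, affine in $p\in\cP$, by cutting off constant forms in a collar inside $N$. Thus $A_p$ equals $p$ on the end. For $p\in\cP^*$, the Dirac operator $D_p$ on $\hat N$ is self-adjoint and Fredholm. If $p$ lies on the line of a filling, we extend $A_p$ flatly and also write $D_p$ for the operator on $Y_{n,R}$.

Let $E\subset L^2_1(\hat N)$ and $E'\subset L^2(\hat N)$ consist of the forms $b$ whose $T^2$-average vanishes on the end. The tangential part of $\cD$ is invertible on non-constant Fourier modes, so $\cD\colon E\to E'$ has closed range. Its kernel consists of $L^2$ harmonic forms. An element $h$ of the orthogonal complement of the range becomes a bounded harmonic form when its average on $\partial N$ is continued constantly along the end, and conversely. The function component vanishes in both cases, by anti-invariance. By \cite{APS}, the kernel is the image of $H^1(N,\partial N;\R)$ in $H^1(N;\R)$, which is zero, and the cokernel is $H^1(N;\R)=\R h$.

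By Stokes' theorem, the linear part of $p\mapsto\langle *F_{A_p},h\rangle$ is $\pm\int_{\partial N}p\wedge h$. The slope $\mu_0-n_*\mu_\infty$ vanishes in $H_1(N;\Q)$. We may therefore scale $h$ so that
\[
\langle *F_{A_p},h\rangle=y-n_*x+\text{const}.
\]
Let $1_N$ be the characteristic function of $N$. Let $b(p,\phi)\in E$ be the solution of $\cD b+(*F_{A_p}+1_Nq(\phi),0)\in\R h$, and define
\[
\Psi(p,\phi)=\bigl(\langle *F_{A_p}+1_Nq(\phi),h\rangle,\ D_p\phi+b(p,\phi)\cdot\phi\bigr)\in\R\times L^2(\hat N)
\]
for $p\in\cP^*$ and $\phi\in L^2_1(\hat N)$. The map $b(p,\phi)$ is compact, and so is multiplication by a fixed element of $L^2_1$. Hence the nonlinear term of $\Psi$ is compact.

The following statement is proved in the Appendix.

\begin{proposition}\label{gluing}
\begin{enumerate}
\item The zeros of $\Psi$ lie over a strip, and they are bounded over each compact subset of $\cP^*$. Thus a path $\gamma$ in $\cP^*$ with ends outside the strip, together with an orientation $o$ of $D_p$ along it, has a degree $\mathcal I(\gamma,o)=\deg(\Psi|_\gamma)$.
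\item Let $p$ vary in a compact segment of the line of a filling. For large $R$, gluing identifies the orientations of $D_p$ on $\hat N$ and on $Y_{n,R}$, continuously in $p$ and $R$. If $\eta$ is supported in $N$ and $D_p+\eta$ is invertible on $\hat N$, the natural orientations correspond.
\item Let $n\ne n_*$ be an integer, and orient $\ell_{n,j}$ by increasing $x$. For large $R$, the degree of $\sw$ on $Y_{n,R}$ for the orientation corresponding to $o$ is $\sgn(n-n_*)\,\mathcal I(\ell_{n,j},o)$.
\end{enumerate}
\end{proposition}

Infinite paths are truncated outside the strip. The number $\mathcal I$ is invariant under homotopies which keep the ends outside the strip, and is additive under concatenation at such ends.

\subsubsection{Step 2}
We now determine the orientations.

\begin{lemma}\label{monodromy}
The orientation of $D_p$ on $\hat N$ is reversed along a small loop around a puncture of $\cP^*$.
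\end{lemma}
\begin{proof}
Fix $p_0$ on the loop. Change $A_p$ on a compact set so that it equals $A_{p_0}$ on $N$ and on a long neck, and then moves linearly to $p$. By Lemma \ref{rotation}, the monodromy is that of the operators $\partial_t+B_{p(t)}$ on $\R\times T^2$, where $p(t)$ runs from $p_0$ to $p$ and $B_p$ is the tangential operator. The real structure preserves each Fourier mode. On all modes but one, the family is Fredholm over the disk bounded by the loop, and has no monodromy. On the remaining mode, $B_p$ acts on $\R^2$ as
\[
\begin{pmatrix}p_1&p_2\\p_2&-p_1\end{pmatrix}
\]
in affine coordinates centered at the puncture. The determinant line is then isomorphic to the positive eigenline of this matrix, which is a M\"obius band.
\end{proof}

Let $o_0$ be the orientation along the line $x=0$ which corresponds to $o_{\fc_\infty}$ by Proposition \ref{gluing}(2). It induces an orientation along each $\ell_{n,j}$ through the intersection point.

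\begin{lemma}\label{sign}
For a suitable common sign of $x,y$, there is an extension $w_0$ of $\fc_\infty$ such that, for all $n\neq n_*$ and $j$,
\[
\deg(G_n,w_{n,j})=\sgn(n-n_*)\,\mathcal I(\ell_{n,j},o_0).
\]
\end{lemma}
\begin{proof}
Let $p=(0,j-\frac n2)$. The $2$-handle cobordism $Z$ from $Y_{\infty,R}$ to $Y_{n,R}$ is the union of $[0,1]\times(N\cup\text{neck})$ and a $4$-ball $Z_0$. Use the connection $A_p$ on the first piece. It extends flatly over $\partial Z_0=V_\infty\cup([0,1]\times T^2)\cup V_n$, and hence over $Z_0$ as a spin connection. This defines an extension $\fc$ of $\fc_\infty$ to $W_n$.

A class in $H_2(W_n)$ which runs once over the handle is the sum of its core and a chain in $W_\infty$, independent of $n$, which bounds the core of $V_\infty$. There is no curvature on the handle. The integral of $c_1$ over the chain is a constant plus $\pm2y(p)$, by Stokes' theorem. We choose the sign of the coordinates so that this sign is $+$. Then $c_1(\fc)=2w_{n,j}$ for a fixed $w_0$.

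Choose $\eta$ supported in $N$ with $D_p+\eta$ invertible on $\hat N$. A small invariant bump function works, by unique continuation. We have $\ind(W_n,\fc)=\ind(W_\infty,\fc_\infty)+\ind(Z)$. In view of Proposition \ref{gluing}, it remains to show that $\ind(Z)$ is even.

Attach the ends to $Z$, and apply Lemma \ref{rotation} along $\R\times T^2$. The operators on $\R\times\hat N$ and $\R^2\times T^2$ are invertible. The remaining piece is a completion $\hat Z_0$ of the ball. Outside a compact set, it is covered by an open subset of $\R\times\hat V_\infty$ and an open subset of $\R\times\hat V_n$, which overlap in $(\text{a half plane})\times T^2$. The operator is invertible on these two models, since $\hat V_\infty$ and $\hat V_n$ have non-negative scalar curvature. An angular partition of unity on the half plane has gradient tending to zero at infinity. So the operator on $\hat Z_0$ is Fredholm, and its index equals $\ind(Z)$ for large $R$. It is a spin Dirac operator in dimension four. Therefore it is quaternionic, and its complex index is even.
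\end{proof}

\begin{proof}[Proof of Proposition \ref{surgery}]
Transport $o_0$ along $y=0$ to an orientation $o_x$ on each column $\{x\}\times\R$, $x\in\Z$. By Lemma \ref{monodromy}, a horizontal step at height $y\in\Z$ carries $o_x$ to $(-1)^yo_{x+1}$.

To each lattice point attach a vertical ray, going up if $y>n_*x$ and down otherwise. A unit step starting at $(x,y)$, together with the rays at its two ends, is a path with ends outside the strip. Let $\hh(x,y)$ and $\vv(x,y)$ be the values of $\mathcal I$ for the step to the right and the step upward, using the orientation $o_x$. They vanish outside a strip.

The line $\ell_{n,j}$ passes through the points $(x+\frac12,y_x)$. It is thus homotopic in $\cP^*$ to the staircase which runs in column $x$ from height $y_{x-1}$ to height $y_x$ and then steps to the right. The transported orientation in column $x$ is $\epsilon_xo_x$. Insert each ray, traversed in both directions, and use additivity. We find that $\mathcal I(\ell_{n,j},o_0)$ is the sum \eqref{stairsum}. Lemma \ref{sign} completes the proof.
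\end{proof}

\subsection{Positive weights and the induction}
\begin{lemma}\label{positive}
Formula \eqref{formula} holds if all weights are positive.
\end{lemma}
\begin{proof}
The link is alternating. By \cite[Section 3]{OS1}, $\partial W$ is an $L$-space, and $d(\partial W,\fs)$ is the maximum of $(c_1(\fc)^2-\sigma(W))/4$ over the extensions $\fc$ of $\fs$. For a state $(T,z)$ we have $|z_e|\le n_e/2$, and hence $\partial z\cdot v+Q(v)/2\ge0$ for all $v\in\Lambda$. This says that $c_1=2\partial z$ attains the maximum. So $\deg(G,\partial z)=1$ by Lemma \ref{Lspace}.

By \eqref{change}, it remains to show that each admissible class modulo $Q\Lambda$ contains $\partial z$ for exactly one state. This is a known type of bijection \cite{Gr,BBY}, and we recall the argument. There are $\det Q$ states by the matrix-tree theorem, so it suffices to prove injectivity.

For a state $(T,z)$, subtract from $z$ the flow along $T$ which sends a fixed small amount from the root to every other vertex. The result $\tilde z$ has $|\tilde z_e|<n_e/2$ exactly for $e\in T$. Suppose that two states satisfy $\partial\tilde z'-\partial\tilde z=Qv$. Pairing with $v$ gives
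\[
\sum_e n_e(\partial e\cdot v)^2\le\sum_e(|\tilde z'_e|+|\tilde z_e|)\,|\partial e\cdot v| .
\]
This forces $\partial e\cdot v=0$ on $T$, so $v=0$. Thus $\tilde z-\tilde z'$ is a cycle. It is a non-negative combination of the clockwise fundamental cycles of $T$, so its clockwise signed area is positive unless it vanishes. The same holds with the two states exchanged. Hence $\tilde z=\tilde z'$, and the states coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Call a system of weights \emph{bad} if $\det Q\ne0$ and \eqref{formula} fails for some $w$. Suppose that the weights are bad and that $G/e$ has nondegenerate form. Let $\fc_\infty$ be the restriction of a failing $w$. Every extension of $\fc_\infty$ to $W_n$ is some $w_{n,j}$. By \eqref{det}, Lemma \ref{comb} and Proposition \ref{surgery}, the difference of the two sides of \eqref{formula}, multiplied by $\sgn\det Q_n$, is a staircase sum. By Lemma \ref{unique}, \emph{the weights remain bad for some arbitrarily large values of $n_e$}.

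The determinant $D=\det Q$ is a homogeneous multilinear polynomial of degree $r=\operatorname{rank}\Lambda$ in the weights. Its derivative $D_e$ with respect to $n_e$ is the determinant for $G/e$. Start with bad weights. By Euler's identity, there are edges $e_1,\dots,e_r$ with $D_{e_1\cdots e_i}\ne0$ at these weights for all $i\le r$. They form a spanning tree. After $n_{e_1}$ is made large, the sequence $e_2,\dots,e_r$ has the same non-vanishing property. So we can make $n_{e_1},\dots,n_{e_r}$ large in turn, keeping the weights bad. We take them so large that $Q$ becomes positive definite. Every contraction is now nondegenerate, and we can make the remaining weights positive in turn. This contradicts Lemma \ref{positive}.
\end{proof}

\section{Examples}
\subsection{The knot $P(-2,3,7)$}
Take a triangle with vertices $0,1,2$ in clockwise order, root $0$, and weights $n_{01}=3$, $n_{02}=7$, $n_{12}=-2$. Then $Q=\left(\begin{smallmatrix}1&2\\2&5\end{smallmatrix}\right)$, and there are $41$ states. After cancellation, $P(c/2)=1$ for
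\[
c=(1,-3),\ (1,-1),\ (1,1),\ (1,3),\ (1,5),
\]
and $P(c/2)=-1$ for $c=(3,7),(-1,-5),(-1,-7),(-3,-5)$. Otherwise $P$ vanishes. For $2w=(1,1)$, the signs in \eqref{formula} are $-,-,+,+,-$ on the first list, and $-$ throughout the second. So the degree is $-1+4=3$, in agreement with \cite{Mi2}.

\subsection{The torus knot $T(2,5)$}
Take a pentagon with all weights $1$. Then $H_1(Y)=\Z/5$ is generated by the class of an edge. The sum of $k$ coherently oriented edges represents $k$ and has $Q^{-1}$-norm $k(5-k)/5$, which is minimal in its class. Hence $\deg(K,\fs_0+k)=1,1,-1,-1,1$ for $k=0,\dots,4$. The Fourier transform takes the value $1=|\Delta_K(i)|$ at the trivial character, and the values $1\pm\sqrt5$ at the others.

\section{Real Heegaard Floer homology and torsion}
\subsection{The degree as a Pfaffian}
Let $K$ be an oriented knot. Then $H=H_1(Y)=\Lambda^*/Q\Lambda$ has odd order. Choose a special diagram \cite{BZ}, so that $F$ is a Seifert surface, $Q$ is even, and $n_e=\pm1$ is the sign of the crossing $e$. Adding cancelling pairs of parallel edges, we may assume that $G$ is $2$-connected. We call the regions of the diagram white or black according as they are vertices or faces of $G$. Choose the root next to the outer region, and put a base point of $K$ between these two regions.

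Draw each crossing with both strands pointing upward. The corners $\mathrm N,\mathrm S$ are white and the corners $\mathrm W,\mathrm E$ are black. In this section $e$ is oriented from $\mathrm S$ to $\mathrm N$. We order the crossings by the positions of their overpasses along $K$. For a spanning tree $T$, let $\det\partial_T=\pm1$ be the determinant of the vectors $\partial e$, $e\in T$, in this order.

Lifting loops to $Y$ gives a homomorphism $\pi_1(S^3\setminus K)\to H\rtimes\Z/2$. Let $(g_e,1)$ be the image of the Wirtinger meridian of the overpass at $e$. An arc above the diagram joining the overpasses at $e$ and $f$ lifts to a loop of class $g_f-g_e$, up to a universal sign.

\begin{proposition}\label{pfaffian}
Up to a sign and a translation, the following equality holds in $\Z[H]$:
\[
\sum_\fs\deg(K,\fs)[\fs-\fs_0]=\sum_T\det\partial_T\,\Bigl[-\sum_{e\in T}g_e\Bigr].
\]
\end{proposition}
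\begin{proof}
For $w\in\Lambda^*$ put $\kappa(w)=(-1)^{Q^{-1}(w)/2}$. This depends only on $w$ modulo $2\Lambda^*$, and
\[
\kappa(w+Qv)=(-1)^{w\cdot v+Q(v)/2}\kappa(w).
\]
Let $w_T=\partial z$ for the state of $T$. By Theorem \ref{main}, the left side is $\pm\sum_T\epsilon(T)\kappa(w_T)[w_T]$. We compare first the classes and then the signs.

The Kauffman state of $T$ \cite{Ka} puts a marker in one corner of each crossing. For $e\in T$ it is the white corner farther from the root in $T$. For $e\notin T$ it is the black corner inside the fundamental cycle. Each region other than the root and the outer region contains exactly one marker. Let $a_e$, respectively $b_e$, be $1$ if the marker is on the left of the over strand, respectively the under strand, and $0$ otherwise. Inspection of the four corners gives
\begin{equation}\label{bits}
e\in T\iff a_e+b_e=1,\qquad w_T=\sum_e n_e(\tfrac12-b_e)\,\partial e .
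\end{equation}

Consider the loop which goes down through a region and returns through the root. Write its image in $H\rtimes\Z/2$ as $(\varphi,0)$ for a white region and $(-\varphi,1)$ for a black one. Then $\varphi(\mathrm N)-\varphi(\mathrm S)=[\partial e]$, and $\varphi(\text{white})-\varphi(\text{black})=g_e$ across the over strand. So the value of $\varphi$ at the marker of $e$ is
\[
1_{e\in T}\,g_e-n_eb_e[\partial e]+(\text{a term independent of }T).
\]
The sum of these values over all $e$ is independent of $T$. By \eqref{bits}, so is $[w_T]+\sum_{e\in T}g_e$.

For the signs, let $\gamma$ be the arc of the diagram between the two passages through $e$ which avoids the base point. Let $\nu_e(T)$ be the number of crossings in $T\setminus\{e\}$ whose overpass is on $\gamma$. We claim that
\begin{equation}\label{loop}
\kappa(w_T+\partial e)=-(-1)^{\nu_e(T)}\kappa(w_T)\qquad\text{if }e\in T.
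\end{equation}
Let $\xi$ be the winding number of the closed curve $\gamma$, as a function on regions. Its restriction to the white regions is an element of $\Lambda$. We have $\partial e\cdot\xi=0$, and $\partial f\cdot\xi=n_f(o_f-u_f)$ for $f\ne e$. Here $o_f,u_f\in\{0,1\}$ record whether $\gamma$ contains the overpass and the underpass of $f$. Counting the ends of the edges of $\gamma$ on the boundary of each white region gives $Q\xi\equiv\partial e\bmod2$.

Let $s$ be the number of self-crossings of $\gamma$. The rest of the diagram crosses $\gamma$ equally often in the two directions, say $k$ times in each. Among the $2s+2k$ passages of $\gamma$ through crossings other than $e$, let $l$ be the number with the marker on the left. By \eqref{bits}, a crossing $f$ contributes to $w_T\cdot\xi+Q(\xi)/2+\nu_e(T)$ the amount
\[
a_f+\tfrac{1+n_f}2,\qquad b_f+\tfrac{1-n_f}2,\qquad a_f+b_f \pmod 2
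\]
when $(o_f,u_f)=(1,0),(0,1),(1,1)$ respectively. The fractions count the crossings of $\gamma$ from right to left. So the total is $l+k$.

Let $\operatorname{rot}$ be the rotation number of $\gamma$ with its corner rounded. Let $\tau=1$ or $-1$ according as the corner turns left or right. Make all crossings orthogonal, and add the Gauss--Bonnet formulas of the regions with multiplicities $\xi$. Since each region with $\xi\ne0$ has one marker, we obtain
\[
\sum_f\bigl(\xi(\text{marker of }f)-\text{average of }\xi\text{ at }f\bigr)=\operatorname{rot}-\tau/4 .
\]
The marker of $e$ is white, so $e$ contributes $-\tau/4$. The other crossings contribute $l-s-k$. Therefore $l+k\equiv\operatorname{rot}+s\equiv1\bmod 2$ by Whitney's formula. This proves \eqref{loop}.

By Kauffman's clock theorem \cite{Ka}, any two states are joined by moves of the following form and their inverses. An edge of the diagram, not the one with the base point, runs from $e$ to $f$. The two markers cross this edge, and $T$ is replaced by $T'=(T\setminus e)\cup f$. Let $u\in\{0,1,2\}$ be the number of ends of this edge which are underpasses. Let $\nu$ be the number of crossings in $T\cap T'$ which lie between $e$ and $f$ in our order. The local picture gives $n_en_f=-(-1)^u$. The head of $e$ is the tail of $f$, so $\det\partial_{T'}=-(-1)^\nu\det\partial_T$.

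By \eqref{bits}, $w_{T'}-w_T$ is, modulo $2$, the sum of those of $\partial e,\partial f$ at which the edge is an underpass. Apply \eqref{loop} to the corresponding pairs among $(T,e)$ and $(T',f)$. The two ends of the edge are consecutive passages, so the numbers $\nu_e(T),\nu_f(T')$ which occur add up to $\nu$ modulo $2$. Hence $\kappa(w_{T'})=(-1)^{u+\nu}\kappa(w_T)$. Thus $\epsilon(T)\kappa(w_T)\det\partial_T$ is independent of $T$.
\end{proof}

For a character $\psi\colon H\to U(1)$, define a skew matrix, indexed by the vertices other than the root, by
\[
M_\psi=\sum_{e<f}\psi(g_e+g_f)\,(\partial e\otimes\partial f-\partial f\otimes\partial e).
\]
The sum of the maximal minors of a matrix $B$ with an even number of rows is $\Pf(B\Omega B^t)$, where $\Omega_{ef}=\sgn(f-e)$ \cite{St}. Proposition \ref{pfaffian} therefore gives
\begin{equation}\label{pf}
\Bigl|\sum_\fs\deg(K,\fs)\psi(\fs-\fs_0)\Bigr|=|\Pf M_\psi| .
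\end{equation}

\subsection{Real Heegaard Floer homology}
We recall the construction of \cite{GM}. Let $\Sigma\subset Y$ be an invariant Heegaard surface of genus $m$ whose sides are exchanged by $\iota$. Take $\beta=\iota(\alpha)$, and a base point $*$ on the fixed circle $C$. Then $\widehat{HFR}(Y)$ is the Floer homology of $\mathbb T_\alpha$ and the fixed set $\mathbb M$ of $\iota$ in $\operatorname{Sym}^m(\Sigma\setminus *)$. Its generators are the invariant points of $\mathbb T_\alpha\cap\mathbb T_\beta$. It splits over the $Spin^c$ structures in the usual way, and the summands do not depend on the diagram. Their Euler characteristics are, up to sign, the signed counts of the points of $\mathbb T_\alpha\cap\mathbb M$.

\begin{theorem}\label{HF}
For every knot $K$ and every $\fs$, we have $|\deg(K,\fs)|=|\chi(\widehat{HFR}(Y,\fs))|$.
\end{theorem}
\begin{proof}
Let $\Sigma=F^+\cup F^-$ be the preimage of $F$. It is the boundary of the handlebody $S^3\setminus\nu(F)$. The white regions $v$ other than the root are a system of meridian disks. Push their boundaries $\alpha_v$ to the upper side of $\nu(F)$, and orient them counterclockwise. Then $\alpha$ meets $C$ and $\beta$ only near the overpasses. At an edge $e$ with ends $v,v'$, the curves $\alpha_v$ and $\alpha_{v'}$ are parallel segments which cross $C$ obliquely. Their signs of crossing are the coefficients of $\partial e$. There is also one pair $\{z,\iota z\}$ with $z\in\alpha_v\cap\beta_{v'}$. If one end of $e$ is the root, only one segment is present.

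A generic point of $\mathbb M$ consists of points of $C\setminus *$ and conjugate pairs. Orient $\mathbb M$ by the order of the former and by $F^+$ for the latter. With the appropriate orientation of $F^+$, this extends across the collision of two real points, as one sees using their sum and discriminant as coordinates.

The generators which use both segments at some crossing cancel in pairs. Indeed, take $C=\R\subset\C$ and write the segments as $p_i+t_i\omega$. The sum of two such points is real when $t_1=-t_2$. The imaginary part of their product is then a quadratic polynomial in $t_1$. Its two roots correspond to the two points on $C$ and to the pair $\{z,\iota z\}$. They have opposite intersection signs and give the same $Spin^c$ structure.

A remaining generator is a matching of the curves $\alpha_v$ with a set $T$ of $m$ crossings. The signs of these matchings add up to the minor $\det\partial_T$, which vanishes unless $T$ is a spanning tree. The difference of the $Spin^c$ structures of two generators is represented by arcs on $\alpha$ together with their images under $\iota$. These are lifts of arcs above the diagram. So the $Spin^c$ structure is $\pm\sum_{e\in T}g_e$ plus a constant.

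By Proposition \ref{pfaffian}, the two functions of $\fs$ in the statement agree up to conjugation and a translation by some $h\in H$. Both are invariant under conjugation. This follows from charge conjugation for the degree, and from the diagram $(-\Sigma,\beta,\alpha)$ for $\widehat{HFR}$. Hence they are invariant under translation by $2h$. Since $H$ has odd order, they are invariant under translation by $h$.
\end{proof}

\subsection{The twisted Alexander invariant}
For a character $\psi$ of $H$, define
\[
\varrho_\psi\colon\pi_1(S^3\setminus K)\to Pin^-(2)=U(1)\cup U(1)j\subset SU(2)
\]
by sending a Wirtinger meridian with image $(g,1)\in H\rtimes\Z/2$ to $\psi(g)^2j$. On the commutator subgroup it is the character $\psi^2$. Let $\Delta_{K,\varrho_\psi}(t)$ be Wada's invariant \cite{Wa}. This is the determinant of the twisted Fox matrix of a presentation of deficiency one, with the column of a meridian $\mu$ deleted, divided by $\det(t\varrho_\psi(\mu)-1)=t^2+1$.

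\begin{theorem}\label{torsion}
For every knot $K$ and every character $\psi$ of $H$,
\[
\Bigl|\sum_\fs\deg(K,\fs)\,\psi(\fs-\fs_0)\Bigr|^2=2\,|\Delta_{K,\varrho_\psi}(1)|.
\]
\end{theorem}
\begin{proof}
Let $\gamma_1,\dots,\gamma_m$ be a standard basis of $\pi_1(F,*)$. Let $x_v$ be the generators of $\pi_1(S^3\setminus F)$ dual to the white disks. The knot group has generators $x_v,\mu$ and relations $\mu\gamma_k^+\mu^{-1}=\gamma_k^-$, where $\gamma_k^\pm$ are the push-offs; compare \cite{Lin}. Conjugate so that $\varrho_\psi(\mu)=j$, and put $V^\pm=\psi^2(\partial\gamma_k^\pm/\partial x_v)$. Then
\[
2|\Delta_{K,\varrho_\psi}(1)|=|\det J|,\qquad J=\begin{pmatrix}V^-&\overline{V^+}\\V^+&-\overline{V^-}\end{pmatrix}.
\]
The character $\psi^2$ restricts on $F^+$ and $F^-$ to mutually inverse characters $\theta^{\pm1}$ of $H_1(F)$. Since $\theta$ has finite cyclic image, we may choose the basis so that $\theta(\gamma_k)=1$ for $k>1$.

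The $v$-th column of $V^\pm$ is a class $a_v^\pm\in H^1(F,*;\theta^{\pm1})$. It is dual to the cooriented arcs $\alpha_v\cap F^\pm$, weighted by parallel transport. Trivialize the coefficients along $C\setminus *$. Then $a^+_v$ and $a^-_v$ have the same end points with the same weights. A loop made of an arc of $\alpha_v$ from $e$ to $f$ and an arc of $C$ has class $\pm(g_f-g_e)/2$ in $H$, because $\iota$ acts on $H$ by $-1$. So the weight at $e$ is $(\partial e)_v\psi(g_e)$, after multiplying each column by a number of modulus one and possibly replacing $\psi$ by $\bar\psi$. Neither change affects the statement.

For weighted arc systems with mutually inverse coefficients, define
\[
\langle a,b\rangle=a\cdot b-\frac12\sum_{p,p'}\sgn(p'-p)\,a_pb_{p'} .
\]
Here $a\cdot b$ counts the interior intersections, and $a_p,b_{p'}$ are the weights of the end points. Two rays which leave the boundary of a half plane at angles $\vartheta,\vartheta'$ have pairing $\frac12\sgn(\vartheta'-\vartheta)$, wherever their end points are. Thus the pairing is unchanged when end points pass each other, and it is defined on cohomology.

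Its determinant has modulus one in the basis dual to the $\gamma_k$. To see this, use the disjoint cocore arcs. The two arcs of one handle have end points in the positions $1,3$ and $2,4$, with weights $1,-1$ and $t,-1$. Here $t=\theta(\gamma_1)$ for the first handle and $t=1$ for the others. So different handles pair trivially. Each $2\times2$ block has one zero diagonal entry, and its off-diagonal entries have modulus one.

Give the target of $J$ the bilinear form $B((a,b),(a',b'))=\langle a,b'\rangle+\langle b,a'\rangle$. The curves $\alpha_v$ are disjoint from each other and from their parallel copies. Hence
\[
\langle a^+_v,\bar a^+_{v'}\rangle-\langle a^-_v,\bar a^-_{v'}\rangle=0,
\]
and the off-diagonal blocks of $J^tBJ$ vanish. The first diagonal block has entries $\langle a_v^-,a^+_{v'}\rangle+\langle a^+_v,a^-_{v'}\rangle$. The two parallel segments at a single crossing contribute nothing, because by the formula for rays the two terms cancel. The end points at distinct crossings contribute $-M_\psi$. The second diagonal block is the complex conjugate of the first up to sign. Therefore $|\det J|^2=|\det M_\psi|^2=|\Pf M_\psi|^4$, and \eqref{pf} completes the proof.
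\end{proof}

\begin{corollary}
For every knot, $\sum_\fs\deg(K,\fs)=\pm\Delta_K(i)$, where $\Delta_K$ is the symmetrized Alexander polynomial. If $\det K=1$, then $|\deg(K)|=|\Delta_K(i)|$.
\end{corollary}
\begin{proof}
For $\psi=1$, the representation is the sum of the characters $\mu\mapsto\pm i$. So $2|\Delta_{K,\varrho_1}(1)|=|\Delta_K(i)\Delta_K(-i)|=\Delta_K(i)^2$.
\end{proof}

\section{Appendix}
Here we prove Proposition \ref{gluing}. Cutting off the quadratic term and rotating the necks are devices taken from S.~Bauer's proof of the connected sum formula \cite{Ba}.

\begin{lemma}\label{rotation}
Let $X_R=X_1\cup([-R,R]\times M)\cup X_2$ carry a Dirac type operator which is translation invariant on the neck. There is a unitary map
\[
U_R\colon L^2(X_R)\oplus L^2(\R\times M)\to L^2(\hat X_1)\oplus L^2(\hat X_2)
\]
which intertwines the operators up to an error of norm $O(1/R)$. It is the identity on $X_1\cup([-R,-R/2]\times M)$, and $U_R^{\pm1}$ are uniformly bounded on $L^2_1$.
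\end{lemma}
\begin{proof}
Over the neck, an element of either side is a pair of sections. Rotate the pair by an angle $\vartheta(t/R)$, where $\vartheta$ is $0$ on $(-\infty,-\frac12]$ and $\pi/2$ on $[\frac12,\infty)$. The error is the term containing $\vartheta'/R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gluing}]
We begin with an estimate which holds on both $\hat N$ and $Y_{n,R}$. Let $\zeta$ be a function equal to $1$ on $N$ and to a constant in $[0,1]$ elsewhere. Suppose that $*F_A-df+\zeta q(\phi)=0$ and $(D_A+f)\phi=0$. The scalar curvature is non-negative outside $N$. Formula \eqref{weitz}, which holds for $L^2_1$ data by density, gives
\[
\|\nabla_A\phi\|^2+\frac12\int_N|\phi|^4\le C\int_N|\phi|^2 .
\]
By Kato's inequality,
\begin{equation}\label{apriori}
\|\phi\|_{L^4(N)}+\bigl\|d|\phi|\bigr\|_{L^2}\le C,
\end{equation}
where $C$ depends only on $N$. Hence $\phi$ is bounded in $L^6$ on each fixed connected compact domain containing $N$.

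(1) By \eqref{apriori}, the source $1_Nq(\phi)$ is bounded in $L^2$ at the zeros of $\Psi$. The first component of $\Psi$ then bounds $|y-n_*x|$. Let $p$ lie in a compact subset of $\cP^*$. The form $b(p,\phi)$ is bounded in $L^2_1$. On the end it solves $\cD b=0$ and has no constant mode, so it decays exponentially, with uniform constants. The Fredholm property and unique continuation give
\begin{equation}\label{elliptic}
\|\phi\|_{L^2_1}\le C\bigl(\|D_p\phi\|_{L^2}+\|\phi\|_{L^2(N)}\bigr).
\end{equation}
Now $D_p\phi=-b\cdot\phi$. On a large compact set this is bounded in $L^2$ by \eqref{apriori}. On the complement $b$ is small in $L^4$, and that part is absorbed into the left side of \eqref{elliptic}. So $\phi$ is bounded in $L^2_1$.

(2) The operator $D_p$ is invertible on $\R\times T^2$. On $\hat V_n$ it is Fredholm, and is invertible by \eqref{weitz}. Give these two operators their natural orientations, and apply Lemma \ref{rotation}.

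(3) For fixed $R$, deform $\zeta$ from $1$ to $1_N$ in the definition of $\sw$. The estimate \eqref{apriori} bounds $\phi$ in $L^6$, hence $b$ in $L^2_1$, and hence $\phi$ in $L^2_1$. So the degree is unchanged, and we may use the source $1_Nq(\phi)$.

Let $E_R\subset L^2_1$ and $E'_R\subset L^2$ consist of the forms on $Y_{n,R}$ whose $T^2$-average vanishes on the neck and on $V_n$. Write $\ell=\ell_{n,j}$, and consider the affine map
\[
\ell\times E_R\to E'_R,\qquad(p,b)\mapsto\cD b+(*F_{A_p},0).
\]
The corresponding map on $\hat N$ is invertible, because $n\ne n_*$. On forms of average zero, $\cD$ is invertible on $\R\times T^2$, and also on $\hat V_n$ by the Bochner formula. The map $U_R$ preserves the conditions on the averages. So our affine map is invertible for large $R$, and its inverse converges to the one on $\hat N$.

Let $(p_R(\phi),b_R(\phi))$ be the preimage of $-(1_Nq(\phi),0)$. This is the solution of the curvature equation on $Y_{n,R}$, in Coulomb gauge relative to the flat connection obtained for $\phi=0$. Thus the degree of $\sw$ is the degree of
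\[
\Psi_R(p,\phi)=\bigl(p-p_R(\phi),\ D_p\phi+b_R(\phi)\cdot\phi\bigr),
\]
where $\ell$ is identified with $\R$ by the function $y-n_*x$.

For bounded sources, $p_R$ converges uniformly to $p_\infty$, and $U_R(b_R,0)$ converges uniformly to $(b_\infty,0)$ in $L^2_1$. By Lemma \ref{rotation}, the estimate \eqref{elliptic} holds on $Y_{n,R}$ with a constant independent of large $R$. The argument of (1) then bounds the zeros of $\Psi_R$ uniformly in $R$.

Add to $\Psi_R$ the invertible operator $D_p$ on $\R\times T^2$, and conjugate by $U_R$. The linear parts converge in norm, and the tails of $b_\infty$ are uniformly small. Hence the resulting maps converge, uniformly on bounded sets, to the sum of $\Psi_\infty$ and the invertible operator $D_p$ on $\hat V_n$. So the degrees of $\Psi_R$ and $\Psi_\infty$ agree for large $R$.

Finally, $\Psi_\infty$ and $\Psi|_\ell$ have the same first component. Where it vanishes, $b(p,\phi)=b_\infty(\phi)$. The linear homotopy between them therefore has a constant zero set. The coordinate $y-n_*x$ on $\ell$ increases with $x$ exactly when $n>n_*$, which accounts for the factor $\sgn(n-n_*)$.
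\end{proof}

\end{document}
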